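\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\numberwithin{equation}{section}

\title{Modica's estimate for the fractional Laplacian in higher dimensions: counterexamples and a splitting theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the pointwise inequality of Modica type, proved for the fractional Laplacian $(-\Delta)^s$ on the line by Cabr\'e, Sol\`a-Morales and Sire, does not extend to higher dimensions. It fails in every dimension $m\ge2$ when $s\ge1/2$ or $s$ is slightly below $1/2$, and in all large dimensions for every other $s$. For potentials of Allen--Cahn type we prove that it nevertheless holds on the nodal set, for all $s$ and on every complete manifold with nonnegative Ricci curvature. Equality at one nodal point splits the manifold and identifies the solution.
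\end{abstract}

\section{Introduction and Main Results}

In what follows $s\in(0,1)$, $a=1-2s$, and $(\M,g)$ is a complete connected $m$-dimensional Riemannian manifold without boundary, with $\mathrm{Ric}\ge0$ and heat semigroup $H_\tau$. We study bounded solutions of
\begin{equation}\label{eq:main}
(-\Delta_g)^su+F'(u)=0,\qquad F\in C^\infty(\R).
\end{equation}
For $k>0$ the resolvent of $(-\Delta_g)^s$ has the form
\begin{equation}\label{eq:res}
R_k=\int_0^\infty H_\tau\,\nu_k(\tau)\,d\tau,
\end{equation}
where $\nu_k>0$ has integral $1/k$ and does not depend on $\M$ (see \cite{Ka}). We read \eqref{eq:main} as $u=R_k(ku-F'(u))$. This does not depend on $k$, and on $\R^m$ it is the usual notion of solution. The extension of $u$ in the sense of \cite{CaS,ST} is
\begin{equation}\label{eq:ext}
U(x,t)=\int_0^\infty H_\tau u(x)\,\pi(t,\tau)\,d\tau,\qquad
\pi(t,\tau)=\frac{t^{2s}e^{-t^2/4\tau}}{4^s\Gamma(s)\tau^{1+s}}.
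\end{equation}
It satisfies $\operatorname{div}(t^a\nabla U)=0$ and $-d_s\lim_{t\to0}t^aU_t=(-\Delta_g)^su$, where $d_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$.

\medskip

For $s=1$ and $F\ge0$, Modica \cite{Mo} proved that bounded solutions on $\R^m$ satisfy $\frac12|\nabla u|^2\le F(u)$. Equality at one point makes $u$ one-dimensional \cite{CGS}. Farina and Oc\'ariz \cite{FO} showed that on $\M$ equality at one point, for a nonconstant solution, also splits the manifold. See \cite{AX,Su} for further results on the local equation.

The nonlocal counterpart of $\frac12|\nabla u|^2$ is
\[
P_T[u](x):=\frac{d_s}{2}\int_0^Tt^a\big(|\nabla_xU|^2-U_t^2\big)(x,t)\,dt,\qquad 0<T\le\infty .
\]
Suppose that
\begin{equation}\label{eq:wells}
F(\pm1)=0,\qquad F''(\pm1)>0,\qquad F>0\ \text{ on }(-1,1).
\end{equation}
Then \eqref{eq:main} has on $\R$ a unique increasing solution $\varphi$ with $\varphi(\pm\infty)=\pm1$ and $\varphi(0)=0$, called the layer, and $\varphi'>0$. It satisfies the Hamiltonian identity $P_\infty[\varphi]=F(\varphi)$ and the Modica-type estimate
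\begin{equation}\label{eq:modica}
P_T[u](x)\le F(u(x))\qquad\text{for all $x$ and $T$}.
\end{equation}
These facts are due to Cabr\'e and Sol\`a-Morales \cite{CSM} for $s=1/2$ and to Cabr\'e and Sire \cite{CS1,CS2} for all $s$. Periodic solutions on the line are treated in \cite{DG}, and $P_\infty[u]-F(u)$ is nonincreasing in the radius for radial solutions \cite{CS1}. To our knowledge, it has been open since \cite{CSM} whether \eqref{eq:modica} holds for bounded solutions in dimension $m\ge2$. The monotonicity formula of \cite{CC}, for instance, was obtained without it.

Our main theorem answers this question in the negative, even if a constant factor is allowed.

\begin{thm}\label{thm:counter}
Let $s\in(0,1)$ and $\Theta\ge1$. There is $m_0$ with the following property. For every $m\ge m_0$ there exist an even nonnegative $F\in C^\infty(\R)$ satisfying \eqref{eq:wells}, a smooth solution $u:\R^m\to[-1,1]$ of \eqref{eq:main} and a point $x_0$ such that
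\[
P_T[u](x_0)>\Theta\,F(u(x_0))\qquad\text{for all large }T\le\infty .
\]
Moreover, there is $s_0=s_0(\Theta)<1/2$ such that one can take $m_0=2$ for all $s\in(s_0,1)$.
\end{thm}

\begin{remark}
The case $s=1/2$, $m=2$ is the boundary reaction problem of \cite{CSM} in a three-dimensional half-space. Since $F\ge0$, the theorem also rules out the refined estimate in which, as in \cite{FO}, $\inf F(u)$ is subtracted from the right-hand side of \eqref{eq:modica}.
\end{remark}

A sharp estimate does survive for the standard potentials. Assume that
\begin{equation}\label{eq:AC}
F\text{ is even},\qquad F(1)=F'(1)=0,\qquad F''\text{ is strictly increasing on }[0,1].
\end{equation}
This implies \eqref{eq:wells}, and the layer is odd by uniqueness. The Allen--Cahn potential $(1-u^2)^2/4$ and the Peierls--Nabarro potential $1+\cos\pi u$ are examples.

\begin{prop}\label{prop:modulus}
Assume \eqref{eq:AC}, and let $u\in C^3(\M)$ be a solution of \eqref{eq:main} with $|u|\le1$. Then, for all $x,y\in\M$,
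\begin{equation}\label{eq:modulus}
|u(x)-u(y)|\le2\varphi\Big(\frac{d(x,y)}2\Big),\qquad |\nabla_gu(x)|\le\varphi'(0).
\end{equation}
\end{prop}

The next proposition gives a bound in which the layer no longer appears.

\begin{prop}\label{prop:nodal}
Let $F$ and $u$ be as in Proposition \ref{prop:modulus}. Then
\begin{equation}\label{eq:nodal}
\frac{d_s}2\int_0^\infty t^a|\nabla_xU(x,t)|^2\,dt\le F(0)\qquad\forall x\in\M .
\end{equation}
In particular, \eqref{eq:modica} holds at every point where $u=0$.
\end{prop}

Equality has the same consequence as in the local case.

\begin{thm}\label{thm:split}
Let $m\ge2$, and let $F$ and $u$ be as in Proposition \ref{prop:modulus}. Suppose that equality holds at one point in \eqref{eq:nodal} or in the second inequality of \eqref{eq:modulus}, or at one pair of distinct points in the first. Then $\M$ is a Riemannian product $\mathcal N\times\R$ with $\mathrm{Ric}(\mathcal N)\ge0$, and $u(p,r)=\varphi(r)$.
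\end{thm}

\begin{remark}
The potentials in Theorem \ref{thm:counter} are constructed together with the solutions, and they are not claimed to satisfy \eqref{eq:AC}. We do not decide whether \eqref{eq:modica} holds off the nodal set under \eqref{eq:AC}, nor whether $m_0=2$ is possible for small $s$.
\end{remark}

Theorem \ref{thm:split} follows the idea of \cite{FO} that the deficit in Modica's inequality detects whether a solution is one-dimensional. We show that $\varphi^{-1}(u)$ has gradient of length one and conclude as in \cite{FO}. Theorem \ref{thm:counter} uses a variational construction. Outside a compactly supported radial bump in the plane, $P_\infty$ is strictly positive, whereas $|\nabla u|^2$ vanishes. In that region we dig a shallow hole, at the bottom of which $F$ vanishes. The drop of $F$ across the edge of the hole is balanced by curvature. This can be done with a negligible effect on $P_\infty$, thanks to surface tension if $s\ge1/2$ and to the large mean curvature of high-dimensional spheres if $s<1/2$.

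Section 2 contains the proofs of the two propositions. Section 3 prepares the construction, and the theorems are proved in Section 4.

\section{Proof of Propositions \ref{prop:modulus} and \ref{prop:nodal}}

We use moduli of continuity, as Andrews and Clutterbuck \cite{AC} did for parabolic equations. Call a bounded, odd, nondecreasing function $\psi$ on $\R$ a \emph{modulus} for $h:\M\to\R$ if $|h(x)-h(y)|\le2\psi(d(x,y)/2)$ for all $x,y$. Let $H^1_\tau$ and $R^1_k$ denote the heat semigroup and the resolvent on $\R$.

Since $\mathrm{Ric}\ge0$, the coupling of Kendall and Cranston \cite{Ke,Cr} provides Brownian motions $X,Y$ on $\M$ and $b$ on $\R$, generated by the respective Laplacians and starting at $x$, $y$ and $d(x,y)/2$, such that $d(X_\tau,Y_\tau)\le2b_{\tau\wedge\tau_0}$. Here $\tau_0$ is the first zero of $b$. For odd $\psi$ the reflection principle gives $\mathbb E\psi(b_{\tau\wedge\tau_0})=H^1_\tau\psi(b_0)$. Therefore
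\begin{equation}\label{eq:coupling}
\psi\text{ is a modulus for }h\quad\Longrightarrow\quad H^1_\tau\psi\text{ is a modulus for }H_\tau h .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:modulus}]
Fix $k>\max_{[-1,1]}|F''|$ and put $J(r)=kr-F'(r)$. On $[-1,1]$ the function $J'$ is positive, even and strictly decreasing in $|r|$. Hence
\begin{equation}\label{eq:J}
J(r_2)-J(r_1)\le2J\Big(\frac{r_2-r_1}2\Big)\qquad(-1\le r_1<r_2\le1),
\end{equation}
with equality only if $r_1=-r_2$. Let $\psi_0=\operatorname{sgn}$ and $\psi_{j+1}=R^1_k(J(\psi_j))$. Since $u=R_k(J(u))$, it follows by induction from \eqref{eq:res}, \eqref{eq:coupling} and \eqref{eq:J} that each $\psi_j$ is a modulus for $u$.

Among odd functions, $R_k^1$ preserves the order on $(0,\infty)$. Thus $\varphi\le\psi_{j+1}\le\psi_j\le1$ there. The limit $\psi$ is an odd nondecreasing solution on $\R$ with limits $\pm1$. It is strictly increasing, since the kernel of $R^1_k$ is positive. By uniqueness of the layer $\psi=\varphi$, which proves \eqref{eq:modulus}.
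\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nodal}]
Let $U^1(r,t)$ be the extension of $\varphi$. By \eqref{eq:ext} and \eqref{eq:coupling}, $U^1(\cdot,t)$ is a modulus for $U(\cdot,t)$, so
\begin{equation}\label{eq:slices}
|\nabla_xU(x,t)|\le U^1_r(0,t).
\end{equation}
As $U^1(0,t)\equiv0$, the Hamiltonian identity at $r=0$ reads $\frac{d_s}2\int_0^\infty t^aU^1_r(0,t)^2dt=F(0)$.
\end{proof}

\section{Some variational results concerning the counterexamples}

Let $\T=\R/\mathbb Z$. We work on $X=\T^2$ or on $X=\R^2\times\T^{m-2}$, and view functions on $X$ as periodic functions on Euclidean space. A function is \emph{admissible} if it is even in the first case, and radial in the $\R^2$ variable in the second. In the second case $r$ denotes the radius in $\R^2$. We write
\[
\langle w,\psi\rangle=\frac12\iint_{X\times X}(w(x)-w(y))(\psi(x)-\psi(y))K(x-y),\qquad[w]^2=\langle w,w\rangle,
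\]
where $K$ is the periodization of the kernel $c_{m,s}|x|^{-m-2s}$ of $(-\Delta)^s$. We also put $\|w\|_{H^s}^2=[w]^2+\int w^2$ and $S_\tau=e^{-\tau(-\Delta)^s}$.

Admissible sequences bounded in $H^s\cap L^1$ are precompact in $L^2$. In the noncompact case this is the argument of \cite{Li}. A unit ball far from the axis has many disjoint rotated copies, so the $H^s$ norm on it is small. Summing Sobolev's inequality over such balls makes the $L^p$ tails small for $p>2$ close to $2$, and one interpolates with $L^1$.

If $U$ is the extension of $w$, let
\[
\D w(x)=\sqrt{d_s}\,t^{a/2}\nabla U(x,t),
\]
an element of $L^2((0,\infty);\R^{m+1})$, whose norm we denote by $\|\cdot\|$. Then $P_\infty[w]=Q(\D w)$ for a quadratic form $Q$ with $|Q|\le\frac12\|\cdot\|^2$. By \cite{CaS},
\begin{equation}\label{eq:iso}
\int_X\|\D w\|^2=[w]^2,
\end{equation}
and $U$ has the least weighted Dirichlet energy among all functions with trace $w$.

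\begin{lemma}\label{lem:D}
\begin{itemize}
\item[(i)] If $s<\gamma<\min\{2s,1\}$, then $\D w$ is continuous and $\sup\|\D w\|\le C\|w\|_{C^\gamma}$.
\item[(ii)] If $|w|\le1$ and $w=0$ on $B_\rho(x)\subset\R^m$, then $\|\D w(x)\|\le C_s(m/\rho^2)^{s/2}$, with $C_s$ independent of $m$.
\item[(iii)] If $z\ne0$ is a nonnegative radial finite measure supported in $\overline{B_\rho}\subset\R^2$, then $P_\infty[z]$ is positive and nonincreasing for $r>\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The extension is the convolution with $c\,t^{2s}(|x|^2+t^2)^{-(m+2s)/2}$. This gives $|\nabla U|\le C\|w\|_{C^\gamma}\min\{t^{\gamma-1},t^{-1}\}$, and dominated convergence applies.

(ii) Write $H_\tau w(x)=\mathbb E\,w(x+\sqrt{2\tau}\,\xi)$ with $\xi$ a standard Gaussian vector. The inequalities of Chebyshev and Cauchy--Schwarz show that $|H_\tau w(x)|$ and $\sqrt{2\tau}\,|\nabla H_\tau w(x)|$ are at most $\min\{1,2m\tau/\rho^2\}^{1/2}$. The norms of $\pi(\cdot,\tau)/\sqrt\tau$ and $\pi_t(\cdot,\tau)$ in $L^2(t^adt)$ are multiples of $\tau^{-1-s/2}$. Now apply Minkowski's inequality in \eqref{eq:ext}.

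(iii) We use the radial computation of \cite{CS1}. For $r>\rho$ we have $t^aU_tU_r=O(t^{2s})$ as $t\to0$, so an integration by parts in $t$ gives
\[
\frac d{dr}P_\infty[z]=d_s\int_0^\infty U_r\big(t^aU_{rr}+(t^aU_t)_t\big)dt=-\frac{d_s}r\int_0^\infty t^aU_r^2\,dt<0 .
\]
Finally, $P_\infty[z]\to0$ as $r\to\infty$.
\end{proof}

The next lemma is a form of Kato's inequality.

\begin{lemma}\label{lem:kato}
Let $[w]<\infty$, $w_+\in L^2$ and $h\in L^1_{\rm loc}$. Suppose that $\langle w,\psi\rangle\le\int h\psi$ for all bounded, compactly supported $\psi\in H^s$ with $0\le\psi\le Cw_+$ for some $C$. Then $(-\Delta)^sw_+\le h\one_{\{w>0\}}$ in the sense of distributions.
\end{lemma}

\begin{proof}
For a test function $\zeta\ge0$ put $\theta=(\zeta-w_+/\tau)_+$ and $\psi=\zeta-\theta=\min\{\zeta,w_+/\tau\}$. Since $\psi w_-=0$, we have $\langle w_+,\psi\rangle\le\langle w,\psi\rangle\le\int h\psi$. From $\langle\zeta-w_+/\tau,\theta\rangle\ge[\theta]^2$ we get $\langle w_+,\theta\rangle\le\tau[\zeta]^2/4$. Add the two inequalities and let $\tau\to0$.
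\end{proof}

Our bumps are extremals of a Nash inequality. In the local case, such extremals were shown to have compact support by Carlen and Loss \cite{CL}. Given $\mu>0$, let $\lambda$ be the largest number for which
\[
q(z):=[z]^2+\mu\Big(\int z\Big)^2-\lambda\int z^2
\]
is nonnegative for all $z\ge0$ in $H^s\cap L^1$. An \emph{extremal} is a function $z\ge0$ with $\int z^2=1$ and $q(z)=0$. We denote by $\Z$ the set of admissible extremals.

Let $z$ be an extremal. If $\psi\in H^s$ and $|\psi|\le Cz$, then $z+h\psi\ge0$ for small $|h|$, so
\begin{equation}\label{eq:var}
q(z,\psi)=0,\qquad q(\psi)\ge0,
\end{equation}
where $q(\cdot,\cdot)$ is the associated bilinear form. Lemma \ref{lem:kato} gives $(-\Delta)^sz\le\lambda z$. Hence $e^{\lambda\tau}S_\tau z$ is nondecreasing in $\tau$, and
\begin{equation}\label{eq:sub}
z\le e^{\lambda\tau}S_\tau z .
\end{equation}
Moreover, for every $b\ge0$ in $C_c^\infty(X)$,
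\begin{equation}\label{eq:barrier}
\lambda z-\mu\int z-(-\Delta)^sb<0\ \text{ on }\{z>b\}\quad\Longrightarrow\quad z\le b .
\end{equation}
Indeed, for $\psi=(z-b)_+$ we have $0\le\langle z-b,\psi\rangle=\int\psi\,(\lambda z-\mu\int z-(-\Delta)^sb)$ by \eqref{eq:var}.

\begin{lemma}\label{lem:torus}
Let $X=\T^2$ and $0<\rho<1/8$. If $\mu$ is large, every $z\in\Z$ is supported in $\overline{B_\rho(p)}$ for one of the four points $p$ with $2p=0$, and each of these points occurs.
\end{lemma}

\begin{proof}
Write $\mu=\ell^{-2-2s}$, and let $|\cdot|$ be the distance on $\T^2$. Extremals exist by compactness, and a test function at scale $\ell$ gives $\lambda\le C\ell^{-2s}$. Let $z$ be any extremal and $\bar m=\int z$. By \eqref{eq:sub} with $\tau=\ell^{2s}$ and the kernel bound of \cite{BG},
\begin{equation}\label{eq:kernel}
z(x)\le C\int\frac{\ell^{2s}z(y)}{(\ell+|x-y|)^{2+2s}}\,dy\le C_1\ell^{-2}\bar m .
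\end{equation}
For smooth $\zeta$, \eqref{eq:var} gives
\[
0\le q(z\zeta)-q(z,z\zeta^2)=\frac12\iint z(x)z(y)(\zeta(x)-\zeta(y))^2\,(K(x-y)-\mu).
\]
We sum over $\zeta=\cos2\pi x_i$ and $\sin2\pi x_i$, $i=1,2$, and obtain
\[
\mu\iint|x-y|^2z(x)z(y)\le C\iint|x-y|^{-2s}z(x)z(y)\le C\ell^{-2s}\bar m^2 .
\]
The last step follows from \eqref{eq:kernel} by splitting at $|x-y|=\ell$. Hence $\int|y-\bar x|^2z(y)\,dy\le C\ell^2\bar m$ for some $\bar x$. Splitting the integral in \eqref{eq:kernel} at $|x-y|=\rho/4$, we find $z\le C_\rho\bar m$ outside $B_{\rho/2}(\bar x)$.

Take $b=C_1\ell^{-2}\bar m\chi$, where $\chi$ is a cut-off supported in $B_\rho(\bar x)$ and equal to $1$ on $B_{\rho/2}(\bar x)$. On $\{z>b\}$ the expression in \eqref{eq:barrier} is at most $\bar m(C_\rho\ell^{-2s}+C_\rho\ell^{-2}-\ell^{-2-2s})$, which is negative for small $\ell$. So $z$ is supported in $\overline{B_\rho(\bar x)}$.

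If $z$ is even, then $|2x|\le2\rho$ on its support, and the first assertion follows. For the second, translate an extremal so that $\bar x=0$, and recall that
\begin{equation}\label{eq:heat}
[z]^2=\frac s{\Gamma(1-s)}\int_0^\infty\Big(\int z^2-\int zH_\tau z\Big)\frac{d\tau}{\tau^{1+s}} .
\end{equation}
The heat kernel of $\T^2$ is a product of two even functions which decrease on $[0,1/2]$. By Riesz's rearrangement inequality, Steiner symmetrization in $x_1$ and then in $x_2$ produces an even extremal supported in $\overline{B_\rho(0)}$. Its translate by $p$ is still even.
\end{proof}

\begin{lemma}\label{lem:cyl}
Let $X=\R^2\times\T^{m-2}$ and $s<1/2$. There is $\mu$, independent of $m$, for which $\lambda=1$ and the following hold for every $\gamma\in(0,2s)$.
\begin{itemize}
\item[(i)] If $z\in H^s\cap L^1$, $0\le z\le M$ and $\int z^2\le2$, there is $\tilde z$ with $\|z-\tilde z\|_{H^s}^2\le q(z)$ and $\|\tilde z\|_{C^\gamma}\le C(s,\gamma,m,M)$.
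\item[(ii)] $\Z$ is nonempty, independent of $m$, and compact in $L^2\cap C^\gamma$. Each $z\in\Z$ is a function of $r$ alone, and $\{z>0\}=\{r<r_z\}$ with $r_z<\infty$.
\item[(iii)] Let $r_*=\min_\Z r_z$. There is $\eta>0$, independent of $m$, such that $Q(Y)>0$ whenever $\|Y-\D z(x)\|\le\eta$ with $z\in\Z$ and $r(x)=r_z=r_*$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\R^2$, $\lambda$ is positive by Nash's inequality and is attained by rearrangement and compactness. By scaling it equals $1$ for a suitable $\mu$. Nonconstant Fourier modes on $\T^{m-2}$ have symbol at least $(2\pi)^{2s}>1$. So $q(z)\ge q(\bar z)+c\|z-\bar z\|_{H^s}^2$, where $\bar z$ is the average of $z$ over $\T^{m-2}$. Thus $\lambda$ and $\Z$ are those of $\R^2$.

(i) Let $\tilde z$ minimize $q(\zeta)+2\int(\zeta-z)^2$ among $\zeta\ge0$. The quadratic part of this functional is $\|\zeta\|^2_{H^s}+\mu(\int\zeta)^2$. Comparison with $z$ gives $q(z)\ge q(\tilde z)+\|z-\tilde z\|^2_{H^s}$, and comparison with $0$ gives $\mu(\int\tilde z)^2\le8$. Upward variations and Lemma \ref{lem:kato} yield
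\[
2z-\mu\int\tilde z\le(1+(-\Delta)^s)\tilde z\le2z .
\]
The H\"older bound follows from \cite{Si}.

(ii) Elements of $\Z$ are uniformly bounded by \eqref{eq:sub}, and hence bounded in every $C^\gamma$, $\gamma<2s$, by (i). They are also bounded in $H^s\cap L^1$, so compactness follows by interpolation. They are nonincreasing in $r$ by the equality case of the fractional rearrangement inequality \cite[Theorem A.1]{FS}, and so tend to zero at infinity. Apply \eqref{eq:barrier} with $b=(\sup z)\chi(r/L)$, where $\chi$ is a cut-off equal to $1$ on $[0,1]$ and $L$ is large. This gives $r_z<\infty$.

(iii) By compactness, $r_*>0$ is attained and $\{z\in\Z:z(r_*)=0\}$ is compact in $C^\gamma$. On this set $P_\infty[z](r_*)$ is positive and continuous, and $\D z$ is bounded, by Lemma \ref{lem:D}(i) and (iii).
\end{proof}

We now describe the hole in the plane for $s\ge1/2$. Put $W(v)=v^2(1-v)^2$, and let $\kappa_\eps=\eps^{1-2s}$ if $s>1/2$ and $\kappa_\eps=|\log\eps|$ if $s=1/2$. For a bounded Lipschitz open set $O\subset\R^2$ and $0\le v\le1$, define
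\[
I_\eps(v,O)=\frac1{\kappa_\eps}\Big(\frac{c_{2,s}}4\iint_{O\times O}\frac{|v(x)-v(y)|^2}{|x-y|^{2+2s}}+\eps^{-2s}\int_OW(v)\Big).
\]
Savin and Valdinoci \cite{SV} proved that, as $\eps\to0$, sequences with bounded $I_\eps$ subconverge in $L^1(O)$ to characteristic functions $\one_E$, and that $I_\eps(\cdot,O)$ $\Gamma$-converges to $c_*\Per(E,O)$ for some $c_*>0$. Their functional also contains the interaction of $O$ with its complement. The version above follows by exhausting $O$ from inside, because $\kappa_\eps\to\infty$.

Let $\Omega=(-1/2,1/2)^2$. On $\T^2$ we set $I_\eps(v)=\kappa_\eps^{-1}(\frac12[v]^2+\eps^{-2s}\int W(v))$, so that $I_\eps(v)\ge I_\eps(v,\Omega)$.

\begin{lemma}\label{lem:disc}
Let $0<r_0<r_1<1/2$ and $D=B_{r_0}(0)$.
\begin{itemize}
\item[(i)] There is $\eta_0>0$ such that every $E\subset\Omega$ with $E=-E$ and $|E\triangle D|\le\eta_0$ satisfies $\Per(E,\Omega)\ge2\sqrt{\pi|E|}$, with equality only for discs centred at $0$.
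\item[(ii)] There are radial $v_\eps:\R^2\to[0,1]$, supported in $\overline{B_{r_1}}$, with $v_\eps\to\one_D$ in $L^1$ and $\limsup I_\eps(v_\eps)\le2\pi r_0c_*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $\Per(E,\Omega)\le2\sqrt{\pi|E|}$, and let $f(R)=|E\setminus B_R|\le\eta_0$ for $r_0<R<1/2$. For almost every $R$, the isoperimetric inequalities in $\R^2$ and in $\Omega$ give
\[
\Per(E,\Omega)-2f'=\Per(E\cap B_R)+\Per(E\setminus B_R,\Omega)\ge2\sqrt{\pi(|E|-f)}+c\sqrt f .
\]
If $\eta_0$ is small, then $-f'\ge c\sqrt f/4$, and $f$ vanishes at some $R<1/2$. So $E$ attains equality in the planar isoperimetric inequality and is a disc, centred at $0$ by symmetry.

(ii) Take a recovery sequence $v=v_\eps$ for $D$ in $\Omega$. For $R$ in a fixed compact subinterval of $(r_0,r_1)$, put $\zeta_R=\min\{1,(R-|x|)_+/\eps\}$ and $v_R=\min\{v,\zeta_R\}$. Then
\begin{align*}
|v_R(x)-v_R(y)|^2&\le|v(x)-v(y)|^2+|\zeta_R(x)-\zeta_R(y)|^{1+s}(v(x)+v(y))^{1-s},\\
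W(v_R)&\le W(v)+v^2\one_{\{R-\eps<|x|<R\}},
\end{align*}
and $\int|\zeta_R(x)-\zeta_R(y)|^{1+s}dR\le|x-y|\min\{1,|x-y|/\eps\}^s$. Pairs with a point in $D$ add $O(1)$ to the double integral. Thus, on average over $R$, the increase of $\kappa_\eps I_\eps(\cdot,\Omega)$ is at most
\[
C+C\Big(\eps^{1-2s}+\int_0^2h^{-2s}\min\{1,h/\eps\}^s\,dh\Big)\int_{\Omega\setminus D}v^{1-s}=o(\kappa_\eps).
\]
Choose a good $R$, extend $v_R$ by zero and take its symmetric decreasing rearrangement, which does not increase the energy on $\R^2$ \cite{FS}. For functions supported in $\overline{B_{r_1}}$, the normalized energies on $\Omega$, $\R^2$ and $\T^2$ differ by $O(1/\kappa_\eps)$.
\end{proof}

Finally we put the bump and the hole together. Fix a smooth $V:\R\to[0,1]$ with $V=0$ on $(-\infty,1/3]$ and $V=1$ on $[2/3,\infty)$. Let $\delta>0$ and $\omega\in(0,\infty]$. Let $\Phi$ be continuous on $[0,\infty)$ and smooth on $(0,\infty)$, with $\Phi(\infty)=\infty$. For $w\ge-\delta$ we always write
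\[
w=z-\delta v,\qquad z=w_+,\qquad v=w_-/\delta .
\]
With $\Psi(\theta_1,\theta_2)=\frac\mu2\theta_1^2-\frac\lambda2\theta_2+(\theta_2-1)^2$ and the convention $\infty\cdot0=0$, define
\[
\E(w)=\frac12[w]^2+\int\omega W(v)+\Phi\Big(\int V(v)\Big)+\Psi\Big(\int z,\int z^2\Big).
\]
Equivalently,
\begin{equation}\label{eq:split}
\begin{split}
\E(w)={}&\frac12q(z)+\Big(\int z^2-1\Big)^2+\delta\iint z(x)v(y)K(x-y)\\
&+\frac{\delta^2}2[v]^2+\int\omega W(v)+\Phi\Big(\int V(v)\Big).
\end{split}
\end{equation}
Let $\mathcal X$ be the set of admissible $w\ge-\delta$ in $L^2$ or, if $X=\T^2$, a closed subset of this set. We also put
\[
M(z)=e^{2\lambda}\big(1+\sup S_1(z-1)_+\big),\qquad M_*=\sup_{\Z}M .
\]
The function $M$ is continuous on $L^2$, and $M_*<\infty$. In the setting of Lemma \ref{lem:cyl}, $M_*$ does not depend on $m$.

\begin{prop}\label{prop:real}
Suppose that $\inf_{\mathcal X}\E<\infty$, and that every minimizer $w$ of $\E$ on $\mathcal X$ has the following properties:
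\begin{itemize}
\item[(a)] $\mathcal X$ contains all admissible functions $\ge-\delta$ which are close to $w$ in $L^2$;
\item[(b)] $\int z^2>1-\lambda/4$ and $-\Phi'(\int V(v))>\lambda M(z)^2$;
\item[(c)] the set where $v>2/3$ and $P_\infty[w]>\Theta\,\omega W(v)$ has positive measure.
\end{itemize}
Then, in the dimension of $X$, there exist $F$, $u$ and $x_0$ as in Theorem \ref{thm:counter}, for the exponent $s$ and for all smaller exponents close to $s$.
\end{prop}

\begin{proof}
It suffices to take $s_j\le s$ with $s_j\to s$ and to find counterexamples along a subsequence.

\emph{Step 1: smooth approximations.} For large $j$ let $\omega_j=\min\{\omega,j\}$. Choose a smooth $W_j\ge0$, vanishing only at $0$ and $1$, with $W_j(\theta)=\theta^2/j$ for $\theta\le0$, $W_j\le\omega_jW$ on $[0,\infty)$, and $W_j=\omega_jW$ on $[1/j,\infty)$. Choose a smooth $Y_j$ with $0\le Y_j(\theta)\le\theta_+$, $Y_j=0$ for $\theta\le1/(2j)$, and $Y_j=\theta$ for $\theta\ge1/j$. Set
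\[
\E_j(w)=\frac12[w]_{s_j}^2+\int W_j(-w/\delta)+\Phi\Big(\int V(-w/\delta)\Big)+\Psi\Big(\int Y_j(w),\int Y_j(w)^2\Big).
\]
A bound on $\E_j$ bounds each of the five integrals appearing here. For fixed $j$ it also bounds $w$ in $L^2$, and hence $(|w|-\tau)_+$ in $H^{s_j}\cap L^1$ for every $\tau>0$. As $V$ and $Y_j$ vanish near zero, the direct method gives a minimizer $w_j\in\mathcal X$. Testing with fixed functions, we get $\limsup\E_j(w_j)\le\inf_{\mathcal X}\E$.

For each $\tau>0$, the functions $(|w_j|-\tau)_+$ are bounded in $H^{s/2}\cap L^1$ for large $j$. Along a subsequence they converge in $L^2$, and $w_j\to w$ in $L^2_{\rm loc}$ and almost everywhere. Hence $\int V(-w_j/\delta)\to\int V(v)$. Also $\int Y_j(w_j)^2\to\int z^2$, because the set $\{w_j\le2\tau\}$ contributes at most $2\tau\int Y_j(w_j)$. By Fatou's lemma for the other terms, $w$ minimizes $\E$ and each term converges. In particular $W_j(-w_j/\delta)\to\omega W(v)$ in $L^1$.

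The fields $\D w_j$, formed with the exponent $s_j$, converge pointwise to $\D w$. Their norms in $L^2(X\times(0,\infty))$ converge by \eqref{eq:iso}. So they converge strongly, and $P_\infty[w_j]\to P_\infty[w]$ in $L^1$.

\emph{Step 2: the equation.} Replacing a function by its maximum with $-\delta$ does not increase $\E_j$. By (a), $w_j$ is therefore critical for $\E_j$ under admissible variations when $j$ is large, and then under all variations by averaging over the symmetry group. Thus $(-\Delta)^{s_j}w_j+G_j'(w_j)=0$, where
\[
G_j(\theta)=W_j(-\theta/\delta)+\Lambda_j\big(1-V(-\theta/\delta)\big)+\alpha_jY_j(\theta)-\beta_jY_j(\theta)^2,
\]
\[
\Lambda_j=-\Phi'\Big(\int V(-w_j/\delta)\Big),\qquad\alpha_j=\mu\int Y_j(w_j)\ge0,\qquad\beta_j=\frac\lambda2-2\Big(\int Y_j(w_j)^2-1\Big).
\]
By (b) we can fix $M>M(z)$ such that $\Lambda_j>\lambda M^2$ and $\beta_j<\lambda$ for large $j$. Then $-G_j'(\theta)\le2\lambda\theta$ for $\theta\ge1$. By Lemma \ref{lem:kato}, applied to $w_j-1$, the function $\zeta=\max\{w_j,1\}$ satisfies $(-\Delta)^{s_j}\zeta\le2\lambda\zeta$. As in \eqref{eq:sub}, $\zeta\le e^{2\lambda}S_1\zeta$. The kernel of $S_1$ is continuous in $L^2$ with respect to the exponent, so $w_j\le M$ for large $j$. By the interior estimates of \cite{Si}, $w_j$ is smooth.

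\emph{Step 3: the potential.} We have $G_j(-\delta)=0$ and $G_j''(-\delta)>0$. Elsewhere on $(-\infty,0]$ one of the first two terms of $G_j$ is positive, and $G_j\ge\Lambda_j-\lambda M^2>0$ on $[0,M]$. Where $-w_j/\delta>2/3$ we have $G_j(w_j)=W_j(-w_j/\delta)$. So (c) and Step 1 give a point at which $P_\infty[w_j]>\Theta G_j(w_j)$. The same inequality then holds for $P_T$ with $T$ large.

Modify $G_j$ on $(M,\infty)$ so that it is smooth, symmetric about $M+1$, and positive except at $-\delta$ and its mirror image. With $L=M+1+\delta$, take $u=(w_j-M-1)/L$ and $F(\theta)=L^{-2}G_j(M+1+L\theta)$.
\end{proof}

\begin{remark}\label{rem:bound}
If $\mathcal X$ is the whole set, every minimizer of $\E$ with $\int z^2>1-\lambda/4$ satisfies $w\le M(z)$. Indeed, decreasing $w$ by small multiples of $\psi$, where $0\le\psi\le C(w-1)_+$, gives $\langle w,\psi\rangle\le2\lambda\int w\psi$. One then argues as in Step 2.
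\end{remark}

\section{Proof of Theorems \ref{thm:counter} and \ref{thm:split}}

A counterexample remains one after adding dummy variables. For Theorem \ref{thm:counter} it is therefore enough to verify the hypotheses of Proposition \ref{prop:real} on $\T^2$ when $s\ge1/2$, and on $\R^2\times\T^{m-2}$ for some $m$ when $s<1/2$. The case $s=1/2$ then provides $s_0$.

\begin{proof}[Proof of Theorem \ref{thm:counter} for $s\ge1/2$]
Let $\mathcal G$ be the field $\D$ of the Dirac mass at $0\in\R^2$. By homogeneity and Lemma \ref{lem:D}(iii),
\[
\|\mathcal G(x)\|=c_1|x|^{-2-s},\qquad Q(\mathcal G(x))=c_2|x|^{-4-2s},\qquad c_2>0 .
\]
The periodization $\mathcal G_{\rm per}=\sum_{i\in\mathbb Z^2}\mathcal G(\cdot+i)$ is continuous off $\mathbb Z^2$, and $\mathcal G_{\rm per}-\mathcal G$ is bounded near $0$. So we can fix $d\in(0,1/4)$ with $Q(\mathcal G_{\rm per}(-d,0))>0$. Put $p=(1/2,0)$. Since $\D z=\mathcal G_{\rm per}*z$, there is $\rho<d/8$ such that
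\begin{equation}\label{eq:positive}
P_\infty[z]>0\quad\text{on }B:=B_\rho(p-(d,0))
\end{equation}
for every nonzero integrable $z\ge0$ on $\T^2$ supported in $\overline{B_\rho(p)}$.

Take $\mu$ from Lemma \ref{lem:torus}. Take $D$ and $\eta_0$ from Lemma \ref{lem:disc}, with $r_0=1/2-d/2$ and $r_1=1/2-d/4$. Then $B\Subset D$, and $\overline{B_{r_1}}$ is disjoint from $\overline{B_\rho(p)}$ in $\T^2$. Fix $\sigma$ with $\sigma c_*/r_0>\lambda M_*^2$, and set
\[
\delta^2=\sigma/\kappa_\eps,\qquad\omega=\delta^2\eps^{-2s},\qquad\Phi(\theta)=\sigma\big((\theta-|D|)^2-2c_*\sqrt{\pi\theta}\big).
\]
Note that $\delta\to0$ as $\eps\to0$. Following the local minimization method of Kohn and Sternberg \cite{KS}, we define $\mathcal X$ by the constraints
\[
\int|v-\one_D|\le\eta_0,\qquad\int_{\T^2\setminus B_{1/4}(p)}z^2\le\frac12 .
\]
The second line of \eqref{eq:split} equals $\sigma I_\eps(v)+\Phi(\int V(v))$. Test $\E$ with the functions of Lemma \ref{lem:disc}(ii) and an element of $\Z$ supported in $\overline{B_\rho(p)}$. This gives $\limsup_{\eps\to0}\inf_{\mathcal X}\E\le0$.

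Let $w_\eps=z_\eps-\delta v_\eps$ be minimizers, along any sequence $\eps\to0$. Then $I_\eps(v_\eps)$ and $\|z_\eps\|_{H^s}$ are bounded. Along a subsequence, $v_\eps\to\one_E$ in $L^1$ and $z_\eps\to z$ in $L^2$. The first line of \eqref{eq:split} is nonnegative, and the lower limit of the second is at least
\[
\sigma c_*\big(\Per(E,\Omega)-2\sqrt{\pi|E|}\big)+\sigma(|E|-|D|)^2 .
\]
By Lemma \ref{lem:disc}(i) we conclude that
\[
E=D,\qquad I_\eps(v_\eps)\to2\pi r_0c_*,\qquad q(z_\eps)\to0,\qquad\int z^2=1 .
\]
Thus $z\in\Z$ and $z_\eps\to z$ in $H^s$. By Lemma \ref{lem:torus} and the second constraint, $z$ is supported in $\overline{B_\rho(p)}$. So both constraints are eventually strict, which is (a). Property (b) follows from $-\Phi'(|D|)=\sigma c_*/r_0$.

For (c), take a disc $B'$ with $B\Subset B'\Subset D$. The $\Gamma$-liminf inequality in $\Omega\setminus\overline{B'}$ accounts for all the energy, so $I_\eps(v_\eps,B')\to0$. In particular $\int_B\omega W(v_\eps)\to0$. Let $\chi\in C^\infty_c(B';[0,1])$ equal $1$ near $\overline B$. Then
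\[
\delta^2[\chi v_\eps]^2\le C\sigma I_\eps(v_\eps,B')+C\delta^2\to0,
\]
while $\delta\D((1-\chi)v_\eps)\to0$ uniformly on $B$ by Lemma \ref{lem:D}(ii). Together with \eqref{eq:iso}, this gives $\int_B\|\D w_\eps-\D z\|^2\to0$. Hence $P_\infty[w_\eps]\to P_\infty[z]$ in $L^1(B)$, and (c) follows from \eqref{eq:positive}. Since the sequence was arbitrary, all minimizers satisfy (a)--(c) when $\eps$ is small.
\end{proof}

For $s<1/2$ the hole will be a thin ring which encircles the bump and is pulled onto its edge.

\begin{proof}[Proof of Theorem \ref{thm:counter} for $s<1/2$]
Take $\mu$, $r_*$ and $\eta$ from Lemma \ref{lem:cyl}.

\emph{Step 1: choice of the dimension.} Let $n=m-1$, let $B^n$ be the unit ball of $\R^n$, and put $e_n=[\one_{B^n}]^2_{\R^n}/|B^n|$. At least half of $B^n$ lies within $1/n$ of its boundary. At such points, comparison with a half-space gives $1-H_\tau\one_{B^n}\ge c$ for $\tau\ge n^{-2}$. So $e_n\ge c_sn^{2s}$ by \eqref{eq:heat}. Put $\sigma=8M_*^2/e_n$. Since $\sigma m^s\to0$, we can fix $m\ge3$ so large that
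\begin{equation}\label{eq:dim}
C_s\sqrt\sigma\,(4m)^{s/2}\le\eta/2,
\end{equation}
with $C_s$ from Lemma \ref{lem:D}(ii). From now on constants may depend on $m$.

For small $R>0$ set
\[
A=2\pi r_*|B^n|R^n,\qquad\delta^2=\sigma R^{2s},\qquad\omega=\infty,\qquad\Phi(\theta)=A\,\phi(\theta/A),
\]
where $\phi(\theta)=(\theta-1)^2-\frac12\sigma e_n\theta^{1-2s/n}$. We let $\mathcal X$ be the whole set. Finite energy now forces $v=\one_E$ for some set $E$. All limits below are taken as $R\to0$.

\emph{Step 2: upper bound.} Let $\mathcal T$ be the tube of radius $R$ around an orbit of the rotations whose radius tends to $\bar r>0$. After rescaling by $R$ it converges to $\R\times B^n$. Moreover
\begin{equation}\label{eq:dist}
|(-\Delta)^s\one_{\mathcal T}|\le C\operatorname{dist}(\cdot,\partial\mathcal T)^{-2s}.
\end{equation}
As $2s<1$, dominated convergence gives
\begin{equation}\label{eq:tube}
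|\mathcal T|/A\to\bar r/r_*,\qquad\delta^2[\one_{\mathcal T}]^2/A\to\sigma e_n\bar r/r_* .
\end{equation}
Test $\E$ with $z-\delta\one_{\mathcal T}$, where $z\in\Z$ and $r_z=r_*<\bar r$. The mixed term in \eqref{eq:split} is $O(\delta A)$. Letting $\bar r\downarrow r_*$, we get $\inf\E\le o(A)$.

Let $w=z-\delta\one_E$ be minimizers, along any sequence $R\to0$. By \eqref{eq:split}, $|E|$ and $q(z)$ are $O(A)$, and $\int z^2\to1$. Along a subsequence $z\to z_*\in\Z$ in $L^2$, and the functions $z$ are uniformly bounded by Remark \ref{rem:bound}. Let $\tilde z$ be given by Lemma \ref{lem:cyl}(i). By interpolation, $\tilde z\to z_*$ in $C^\gamma$ for every $\gamma<2s$. If $r_1<r_{z_*}$, then $\tilde z-z\ge c>0$ on $E\cap\{r<r_1\}$. Sobolev's inequality with an exponent $p>2$ gives $\int|z-\tilde z|^p\le CA^{p/2}$, so
\begin{equation}\label{eq:outside}
|E\cap\{r<r_1\}|=o(A).
\end{equation}

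\emph{Step 3: lower bound.} Suppose that \eqref{eq:outside} holds for some $r_1$, and let $0<r_0<r_2<r_1$. Lift $E$ to $\R^m$. Let $\hat E$ be its intersection with the set $O$ where $r>r'$ and the last $m-2$ variables $y$ lie in a unit cube. Then
\[
[\one_{\hat E}]^2_{\R^m}\le[\one_E]^2+C\int_{\hat E}\operatorname{dist}(\cdot,\partial O)^{-2s}.
\]
By averaging over $r'\in(r_2,r_1)$ and over the position of the cube, we can make the last term $O(A)$. Also $|\hat E|=|E|-o(A)$.

Let $\hat U$ be the extension of $\one_{\hat E}$. By Plancherel's theorem, with $\mathcal F$ the Fourier transform,
\[
\int t^a\hat U^2=c\int|\xi|^{2s-2}|\mathcal F\one_{\hat E}|^2\le C(|\hat E|^2+|\hat E|)=O(A).
\]
Hence multiplying $\hat U$ by a cut-off which vanishes for $r\le r_0$ and equals $1$ for $r\ge r_2$ increases its weighted Dirichlet norm by at most $O(\sqrt A)$. Pass to the coordinates $(\theta,y)\in\R^n$, where $\theta=r^2/(2r_0)$, and let $E'$ be the image of $\hat E$. The volume element becomes $2\pi r_0\,d\theta\,dy$, and $|\partial_rf|\ge|\partial_\theta f|$ for $r\ge r_0$. The minimality of the extension and the fractional isoperimetric inequality \cite{FS} give
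\begin{equation}\label{eq:lower}
\delta^2[\one_E]^2+o(A)\ge2\pi r_0\,\delta^2[\one_{E'}]^2_{\R^n}\ge\sigma e_nA\Big(\frac{r_0}{r_*}\Big)^{2s/n}\Big(\frac{|\hat E|}A\Big)^{1-2s/n}.
\end{equation}

\emph{Step 4: the hole is a tube.} Insert \eqref{eq:lower} in \eqref{eq:split} and let $r_0\uparrow r_{z_*}\ge r_*$. Since $\E(w)\le o(A)$, we find
\begin{equation}\label{eq:limits}
|E|/A\to1,\qquad r_{z_*}=r_*,\qquad q(z)=o(A),\qquad\delta^2[\one_E]^2/A\to\sigma e_n .
\end{equation}
Now let $r_0\uparrow r_*$ slowly as $R\to0$. Then $E'$ is asymptotically optimal in the isoperimetric inequality. By \cite{FMM}, the isoperimetric deficit controls a power of the normalized $L^1$ distance to a ball. So $E'$ differs from a ball of radius $R$ by a set of measure $o(R^n)$.

The value of $r$ at the centre of this ball tends to $r_*$. Otherwise \eqref{eq:outside} would hold along a subsequence for some $r_1>r_*$, and \eqref{eq:lower} with $r_0>r_*$ would contradict \eqref{eq:limits}. Thus $d\theta/dr\to1$ on the ball, and $|E\triangle\mathcal T|=o(A)$ for tubes $\mathcal T$ with $\bar r=r_*$.

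For $0<h<1$, \eqref{eq:dist} gives
\[
\delta^2|\langle\one_{\mathcal T},\one_E-\one_{\mathcal T}\rangle|\le Ch^{-2s}|E\triangle\mathcal T|+Ch^{1-2s}A,
\]
so the left-hand side is $o(A)$. With \eqref{eq:tube} and \eqref{eq:limits}, this yields $\delta^2[\one_E-\one_{\mathcal T}]^2=o(A)$. Therefore
\[
w=\tilde z-\delta\one_{\mathcal T}+\psi,\qquad[\psi]^2=o(A).
\]

\emph{Step 5: conclusion.} Property (a) is trivial, and (b) follows from $-\phi'(1)\ge\sigma e_n/4=2M_*^2$. For (c), let $\mathcal T'$ be the concentric tube of radius $R/2$. Its volume is comparable to $A$. By \eqref{eq:iso}, outside a set of measure $o(A)$ its points belong to $E$ and satisfy $\|\D\psi\|\le\eta/4$. On $\mathcal T'$ we have $\delta\|\D\one_{\mathcal T}\|\le\eta/2$, by \eqref{eq:dim} and Lemma \ref{lem:D}(ii) applied to $1-\one_{\mathcal T}$. By Lemma \ref{lem:D}(i), $\D\tilde z$ differs there by $o(1)$ from the value of $\D z_*$ at the nearest point with $r=r_*$. Lemma \ref{lem:cyl}(iii) now gives (c). As before, all minimizers satisfy (a)--(c) when $R$ is small.
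\end{proof}

It remains to prove the splitting theorem.

\begin{proof}[Proof of Theorem \ref{thm:split}]
Equality in \eqref{eq:nodal} at $x_0$ forces equality in \eqref{eq:slices} for all $t$. Letting $t\to0$ gives $|\nabla_gu(x_0)|=\varphi'(0)$. So we may assume that equality holds in \eqref{eq:modulus}. Let $L$ be the linear functional which realizes it: either $Lf=f(x_0)-f(y_0)$ with $x_0\ne y_0$, or $Lf=df_{x_0}(\xi)$ with $|\xi|=1$.

With $J$ and $k$ as in Section 2, put $h=J(u)$ and $\psi=J(\varphi)$. Then $\psi$ is a modulus for $h$. We have $Lu=\int L(H_\tau h)\nu_k\,d\tau$ and $\varphi=R^1_k\psi$. By \eqref{eq:coupling}, it follows that for almost every $\tau$
\begin{equation}\label{eq:max}
h\text{ maximizes }L(H_\tau\,\cdot\,)\text{ among all functions with modulus }\psi .
\end{equation}
The solution $u$ is not constant and $R_k$ has a positive kernel, so $|u|<1$. Hence $v=\varphi^{-1}(u)$ belongs to $C^3(\M)$.

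We claim that $|\nabla_gv(x)|=1$ whenever $u(x)\ne0$. Suppose first that $|h(x)-h(y)|=2\psi(d(x,y)/2)$ for some $y\ne x$, say with $h(x)>h(y)$. The equality case of \eqref{eq:J} gives $u(x)=-u(y)=\varphi(d(x,y)/2)$. The function
\[
x'\mapsto2\varphi^{-1}\Big(\frac{u(x')-u(y)}2\Big)
\]
then touches $d(\cdot,y)$ from below at $x$, so its gradient at $x$ has length one. That gradient is $\nabla_gv(x)$.

Suppose next that there is no such $y$. Since $u(x)\ne0$, we have $|\nabla_gh(x)|<J'(0)\varphi'(0)=\psi'(0)$. Also $\sup_y|h(x)-h(y)|<2k=2\psi(\infty)$. The first fact controls the points $y$ near $x$ and the second those far from $x$. Using compactness for the remaining ones, we find $c>0$ and a neighbourhood $O$ of $x$ such that
\[
|h(x')-h(y)|\le2\psi\Big(\frac{d(x',y)}2\Big)-c\min\{1,d(x',y)\}\qquad(x'\in O,\ y\in\M).
\]
So for $\zeta\in C_c^\infty(O)$ and small $|\theta|$, the function $h+\theta\zeta$ still has modulus $\psi$. By \eqref{eq:max}, $L(H_\tau\zeta)=0$ for almost every $\tau$, and hence $L((1-\Delta_g)^{-1}\zeta)=0$.

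Let $G$ be the kernel of $(1-\Delta_g)^{-1}$, and put $f(y)=L(G(\cdot,y))$. This function is locally integrable, solves $(1-\Delta_g)f=L$, and vanishes almost everywhere on $O$. The support of $L$ has at most two points, so its complement is connected. Unique continuation \cite{Ar} gives $f=0$, which contradicts $L\ne0$. This proves the claim.

Thus $|\nabla_gv|$ equals $1$ on the closure of $\{u\ne0\}$ and $0$ on its complement. By continuity and connectedness, $|\nabla_gv|\equiv1$. Bochner's formula gives
\[
g(\nabla_gv,\nabla_g\Delta_gv)=-|\nabla_g^2v|^2-\mathrm{Ric}(\nabla_gv,\nabla_gv)\le-\frac{(\Delta_gv)^2}m .
\]
The integral curves of $\nabla_gv$ are defined on all of $\R$, and the only function on $\R$ with $y'\le-y^2/m$ is $y=0$. So $v$ is harmonic and $\nabla_gv$ is parallel. As in \cite{FO}, the flow of $\nabla_gv$ is an isometry from $\mathcal N\times\R$ onto $\M$, where $\mathcal N=\{v=0\}$, and $u=\varphi(v)$ has the stated form.
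\end{proof}

\begin{thebibliography}{FMM}
\small
\bibitem[AC]{AC} B. Andrews, J. Clutterbuck, Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue, \emph{Anal. PDE} 6 (2013).
\bibitem[AX]{AX} B. Andrews, C. Xiong, Gradient estimates via two-point functions for elliptic equations on manifolds, \emph{Adv. Math.} 349 (2019).
\bibitem[Ar]{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem[BG]{BG} R. M. Blumenthal, R. K. Getoor, Some theorems on stable processes, \emph{Trans. Amer. Math. Soc.} 95 (1960).
\bibitem[CC]{CC} X. Cabr\'e, E. Cinti, Sharp energy estimates for nonlinear fractional diffusion equations, \emph{Calc. Var. Partial Differential Equations} 49 (2014).
\bibitem[CS1]{CS1} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians, I: Regularity, maximum principles, and Hamiltonian estimates, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
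\bibitem[CS2]{CS2} X. Cabr\'e, Y. Sire, Nonlinear equations for fractional Laplacians II: Existence, uniqueness, and qualitative properties of solutions, \emph{Trans. Amer. Math. Soc.} 367 (2015).
\bibitem[CSM]{CSM} X. Cabr\'e, J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem[CGS]{CGS} L. Caffarelli, N. Garofalo, F. Segala, A gradient bound for entire solutions of quasi-linear equations and its consequences, \emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem[CaS]{CaS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem[CL]{CL} E. Carlen, M. Loss, Sharp constant in Nash's inequality, \emph{Internat. Math. Res. Notices} (1993).
\bibitem[Cr]{Cr} M. Cranston, Gradient estimates on manifolds using coupling, \emph{J. Funct. Anal.} 99 (1991).
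\bibitem[DG]{DG} Z. Du, C. Gui, Further study on periodic solutions of elliptic equations with a fractional Laplacian, \emph{Nonlinear Anal.} 193 (2020).
\bibitem[FO]{FO} A. Farina, J. Oc\'ariz, Splitting theorems on complete Riemannian manifolds with nonnegative Ricci curvature, arXiv preprint (2020).
\bibitem[FS]{FS} R. Frank, R. Seiringer, Non-linear ground state representations and sharp Hardy inequalities, \emph{J. Funct. Anal.} 255 (2008).
\bibitem[FMM]{FMM} N. Fusco, V. Millot, M. Morini, A quantitative isoperimetric inequality for fractional perimeters, \emph{J. Funct. Anal.} 261 (2011).
\bibitem[Ka]{Ka} T. Kato, Note on fractional powers of linear operators, \emph{Proc. Japan Acad.} 36 (1960).
\bibitem[Ke]{Ke} W. S. Kendall, Nonnegative Ricci curvature and the Brownian coupling property, \emph{Stochastics} 19 (1986).
\bibitem[KS]{KS} R. Kohn, P. Sternberg, Local minimisers and singular perturbations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).
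\bibitem[Li]{Li} P.-L. Lions, Sym\'etrie et compacit\'e dans les espaces de Sobolev, \emph{J. Funct. Anal.} 49 (1982).
\bibitem[Mo]{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem[SV]{SV} O. Savin, E. Valdinoci, $\Gamma$-convergence for nonlocal phase transitions, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012).
\bibitem[Si]{Si} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, \emph{Comm. Pure Appl. Math.} 60 (2007), Propositions 2.8 and 2.9.
\bibitem[ST]{ST} P. R. Stinga, J. L. Torrea, Extension problem and Harnack's inequality for some fractional operators, \emph{Comm. Partial Differential Equations} 35 (2010).
\bibitem[Su]{Su} L. Sun, Sharp gradient comparison and rigidity for semilinear equations on manifolds, arXiv:2610.34207.
\end{thebibliography}

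\end{document}
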